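\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F_2}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Pivot-minors and quasi-polynomial $\chi$-boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Choi, Kwon, and Oum that excluding a pivot-minor bounds the chromatic number in terms of the clique number. Our bound is quasi-polynomial: for every graph $H$ there exists $c$ such that every graph with clique number $\omega$ and no pivot-minor isomorphic to $H$ has chromatic number at most $2^{c(\log\omega)^4}$.
\end{abstract}

\section{Introduction}

A class of graphs is \emph{$\chi$-bounded} if there is a function $f$ such that $\chi(G)\le f(\omega(G))$ for every graph $G$ in the class, where $\chi$ and $\omega$ denote the chromatic and clique numbers. Davies~\cite{Dvertex} proved Geelen's conjecture that proper vertex-minor-closed classes are $\chi$-bounded. Choi, Kwon, and Oum~\cite{CKO} made the stronger conjecture that the same holds for pivot-minors.

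Kim, Kwon, Oum, and Sivaraman~\cite{KKOS} asked whether there is even a polynomial bound, and Kim and Oum~\cite{KO} conjectured that there is. This would imply that proper pivot-minor-closed classes have the Erd\H{o}s-Hajnal property, and Davies~\cite{Dpivot} proved that they do. His theorem gives no bound on the chromatic number. We prove a quasi-polynomial one. Logarithms are to base 2.

\begin{theorem}\label{main}
For every graph $H$, there exists $c>0$ such that $\chi(G)\le 2^{c(\log\omega(G))^4}$ for every non-null graph $G$ with no pivot-minor isomorphic to $H$.
\end{theorem}

In particular, the conjecture of Choi, Kwon, and Oum holds.

\begin{corollary}
Every proper pivot-minor-closed class of graphs is $\chi$-bounded.
\end{corollary}

Theorem~\ref{main} says more than its corollary, since the optimal function for a hereditary $\chi$-bounded class can grow arbitrarily fast~\cite{BDW}. It does not settle the polynomial conjecture of Kim and Oum.

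Choi, Kwon, and Oum~\cite{CKO} proved their conjecture when $H$ is a cycle; this case also follows from a theorem of Scott and Seymour~\cite{SS}. Polynomial bounds are known for circle graphs~\cite{DM} and for graphs of bounded rank-width~\cite{BP}. Davies~\cite{Dvertex} reduced the conjecture to showing that the chromatic number is controlled by that of balls of radius two. Recently, Hickingbotham, Illingworth, Micek, and Walczak~\cite{HIMW} gave a new proof of Geelen's conjecture, using the fact that proper vertex-minor-closed classes exclude a planar induced minor. This fact fails for pivot-minors, as both bipartite graphs and line graphs show.

Our proof first shows that every graph whose chromatic number is much larger than that of its neighbourhoods has many pairwise anticomplete connected sets that cannot be separated by a set of small chromatic number. The two examples above then cease to be obstacles, since a part of the graph that behaves like either of them provides such a separator. In the resulting structure we find the pivot-minor by linear algebra.

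Section~\ref{sec:pivot} contains the algebraic preliminaries. In Section~\ref{sec:mass} we reduce Theorem~\ref{main} to two lemmas and outline the rest of the paper.

\section{Pivot-minors and links}\label{sec:pivot}

We identify a vertex set with the subgraph it induces, and write $N(\cdot)$ and $N[\cdot]$ for open and closed neighbourhoods. Two disjoint sets \emph{touch} if there is an edge between them, and are \emph{anticomplete} otherwise. A set $Z$ \emph{covers} a disjoint set $Y$ if each vertex of $Y$ has a neighbour in $Z$.

To \emph{pivot} an edge $uv$, we complement the edges between each two of $N(u)\setminus N[v]$, $N(v)\setminus N[u]$ and $N(u)\cap N(v)$, and exchange the names of $u$ and $v$. A \emph{pivot-minor} is obtained by pivots and vertex deletions. A graph is \emph{$h$-universal} if it has every $h$-vertex graph as a pivot-minor. Throughout, $h\ge4$. Every subdivision of $K_h$ in which each edge becomes a path of odd length at least three is $h$-universal~\cite[Lemma 2.2]{Dpivot}.

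We regard the vertices of $G$ as a basis of $\F^{V(G)}$, and write $\ip xy$ for the alternating form given by the adjacency matrix $A$. For functionals $\alpha,\beta$, let $(\alpha\wedge\beta)(x,y)=\alpha(x)\beta(y)+\beta(x)\alpha(y)$. The \emph{trace} of a vector $x$ on a set $S$ is $\{v\in S:\ip xv=1\}$.

A set $U$ is \emph{nonsingular} if $A[U]$ is. For $x\notin U$ there is then a unique $\tilde x\in x+\F^U$ orthogonal to $\F^U$. \emph{Contracting} $U$ gives the graph $G/U$ on $V(G)\setminus U$ with adjacency $\ip{\tilde x}{y}=\ip{\tilde x}{\tilde y}$; its adjacency matrix is the Schur complement of $A[U]$. Contracting an edge amounts to pivoting it and deleting its ends. Schur complements can be taken in stages, so $G/U$ is always a pivot-minor of $G$. Let $f_U(x,y)=\ip{\tilde x}{y}+\ip xy$ be the alternating form recording the change. Note that $f_U(x,\cdot)=0$ if $x$ has no neighbour in $U$, and that the forms of pairwise anticomplete sets add.

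\begin{lemma}\label{kernel}
Let $Q$ be a stable set, let $R\subseteq V(G)\setminus Q$, and let $K$ be the space of vectors in $\F^R$ orthogonal to every $q\in Q$. Let $S\subseteq R$ be such that the restriction $K\to\F^S$ is bijective, and let $\hat x\in K$ be the preimage of $x\in S$. Then the graph on $S$ with adjacency $\ip{\hat x}{\hat y}$ is a pivot-minor of $G$.
\end{lemma}

\begin{proof}
We may assume that the vertices of $Q$ have linearly independent traces on $R$. Then $A[Q,R\setminus S]$ is square and nonsingular, so $Q\cup(R\setminus S)$ is nonsingular. Contract it. For $x\in S$ we have $\tilde x\in\hat x+\F^Q$, and so $\ip{\tilde x}{\tilde y}=\ip{\hat x}{\hat y}$.
\end{proof}

A \emph{link} is a set $Q$ such that the kernel of $A[Q]$ has exactly one nonzero vector $z$. An induced path with an odd number of vertices is an example. The \emph{functional} of $Q$ is $\lambda_Q=\ip z\cdot$, and $Q$ \emph{joins} $x$ and $y$ if $\lambda_Q(x)=\lambda_Q(y)=1$. If $q$ is in the support of $z$, then $Q\setminus\{q\}$ is nonsingular, and after contracting it the neighbours of $q$ are the vertices $x$ with $\lambda_Q(x)=1$.

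Suppose that $Q$ joins two vertices $x,y\notin Q$, and that no other vertex outside $Q$ has a neighbour in $Q$. Contracting $Q\setminus\{q\}$ and then $\{q,y\}$ removes $Q$ and replaces $x,y$ by a single vertex, whose neighbourhood is the symmetric difference of theirs. Nothing else changes. We call this \emph{merging} $x$ and $y$.

\begin{lemma}\label{span}
Let $Q_1,\dots,Q_a$ be links and $U_1,\dots,U_b$ nonsingular sets, all pairwise anticomplete and disjoint from a set $R$. Suppose that the common kernel $K\subseteq\F^R$ of the $\lambda_{Q_i}$ has dimension $h$, and that the forms $f_{U_i}$ span the alternating forms on $K$. Then $G$ is $h$-universal.
\end{lemma}

\begin{proof}
Reduce each link to one vertex as above; this adds a fixed form on $\F^R$. By contracting some of the $U_i$ and deleting the others, we can make the form on $K$ whatever we wish. Now apply Lemma~\ref{kernel}.
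\end{proof}

\begin{lemma}\label{link}
Let $Z$ be a connected set with a root. Let $x,y$ be vectors whose traces on $Z$ are nonempty and have distances of equal parity from the root in $G[Z]$. Then some link in $Z$ joins $x$ and $y$.
\end{lemma}

\begin{proof}
Let $p_0\cdots p_d$ and $q_0\cdots q_e$ be shortest paths from the root to the traces of $x$ and $y$, where $d\le e$. If the second path can be chosen so that $\ip x{q_i}=1$ for some $i\equiv e\pmod2$, then take the largest such $i$, and $q_i\cdots q_e$ is the desired link. So assume that it cannot. Then $p_d\ne q_d$, we have $\ip y{p_d}=0$, and $p_d$ is not adjacent to $q_{d+1}$.

Choose $i\le d$ largest such that some $w\in\{p_{i-1},q_{i-1}\}$ is adjacent to both $p_i$ and $q_i$, and let $Q=\{w,p_i,\dots,p_d,q_i,\dots,q_e\}$. Then $G[Q]$ is a path with some chords $p_jq_j$. A kernel vector of $A[Q]$ is determined by its entries at $p_d$ and $q_e$. As $|Q|$ is odd and alternating matrices have even rank, $Q$ is a link.

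Let $\zeta_{d+1}=0$, $\zeta_d=1$, and $\zeta_{j-1}=\zeta_{j+1}+\ip{p_j}{q_j}\zeta_j$ for $i\le j\le d$. The kernel vector has entry $\zeta_j$ at $p_j$ and $q_j$ for $i\le j\le d$, entry $\zeta_{i-1}$ at $w$, entry $1$ at $q_{d+2},q_{d+4},\dots,q_e$, and entry $0$ elsewhere. Its support meets the trace of $x$ only in $p_d$, and that of $y$ only in $q_e$.
\end{proof}

\section{Masses and control}\label{sec:mass}

Following Chudnovsky, Scott, Seymour, and Spirkl~\cite{CSSS}, a \emph{mass} on $G$ is a monotone subadditive function $\mu$ on the subsets of $V(G)$ with $\mu(\emptyset)=0$ and $\mu(V(G))=1$. A set $X$ is \emph{$s$-sparse} if $\mu(N(v)\cap X)\le\mu(X)/s$ for all $v\in X$. Let $\tau(G)$ be the maximum of $\chi(N[v])$ over $v\in V(G)$. Theorem~\ref{main} follows from two lemmas.

\begin{lemma}\label{sparse}
For every $h$ there exists $c$ with the following property. Let $s\ge\omega\ge2$, let $G$ be a graph with $\omega(G)\le\omega$ that is not $h$-universal, and let $\mu$ be a mass on $G$. Then there is an $s$-sparse set $X$ with $\mu(X)\ge s^{-c\log\omega}$.
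\end{lemma}

\begin{lemma}\label{control}
For every $h$ there exists $c'$ such that, for all $\omega\ge2$, every graph $G$ with $\omega(G)\le\omega$ that is not $h$-universal satisfies $\chi(G)\le2^{c'(\log\omega)^3}\tau(G)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main} assuming Lemmas~\ref{sparse} and~\ref{control}]
Let $h=\max\{4,|V(H)|\}$. We may assume that $\omega=\omega(G)\ge2$ and $c'\ge1$. Let $s=2\cdot2^{c'(\log\omega)^3}$, and let $X$ be given by Lemma~\ref{sparse} for the mass $\chi(\cdot)/\chi(G)$. Applying Lemma~\ref{control} to $G[X]$ gives $\chi(X)\le\frac s2(\chi(X)/s+1)$, so $\chi(X)\le s$. Hence $\chi(G)\le s^{1+c\log\omega}$, as required.
\end{proof}

We prove Lemma~\ref{sparse} in Section~\ref{sec:sparse}. It is a relative of R\"odl's theorem for arbitrary masses; compare the chromatic density arguments of Nguyen~\cite{N} for $P_5$-free graphs. The remaining sections prove Lemma~\ref{control}. Section~\ref{sec:frame} finds the inseparable connected sets, and Section~\ref{sec:gadget} provides two ways to connect them. Section~\ref{sec:array} shows that a large array of such connections is $h$-universal. Section~\ref{sec:control} constructs the array, using Lemma~\ref{sparse} again with a different mass.

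\section{Finding a sparse set}\label{sec:sparse}

Lemma~\ref{sparse} follows by applying the next lemma repeatedly, rescaling the mass each time. Indeed, the clique number can drop by a factor $1-\epsilon$ at most $\epsilon^{-1}\ln\omega$ times. The use of large cliques in~(2) below is similar to that of Scott, Seymour, and Spirkl~\cite{SSS}.

\begin{lemma}
For every $h$ there exist $\epsilon,c>0$ with the following property. Let $G$ be a graph that is not $h$-universal, let $\mu$ be a mass on $G$, and let $s\ge\max\{2,\omega(G)\}$. Then some set $X$ with $\mu(X)\ge s^{-c}$ is $s$-sparse or has $\omega(X)\le(1-\epsilon)\omega(G)$.
\end{lemma}

\begin{proof}
Let $m=4h^2$, $n=4^m(h+2)$, $\epsilon=1/(10mn)$ and $\omega=\omega(G)$, and suppose that there is no such $X$. Below, \emph{large} means of mass at least $s^{-a}$. The exponent $a$ increases a bounded number of times, by amounts depending only on $h$, and we take $c$ to exceed its final value. So no large set is $s$-sparse, and every large set contains a clique of size more than $(1-\epsilon)\omega$.

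\medskip\noindent(1) \emph{Every large set $X$ contains a vertex $v$ and a large set $X'\subseteq N(v)$ such that $(N(x)\cap X)\setminus N(v)$ is large for every $x\in X'$.}

Let $M=\mu(X)/(2s^2)$, $X_0=X$ and $X_{i+1}=\{x\in X_i:\mu(N(x)\cap X_i)\ge M\}$. Then $\mu(X_i\setminus X_{i+1})<sM$, since otherwise this set would be large and $s$-sparse. So $X_\omega\ne\emptyset$. For $v\in X$, let $B(v)$ be the set of $x\in N(v)\cap X$ with $\mu((N(x)\cap X)\setminus N(v))\ge M/(2s)$.

Suppose that every $B(v)$ has mass less than $M/(2s)$. Choose $y_1\in X_\omega$, and for $i=1,\dots,\omega$ choose $y_{i+1}\in X_{\omega-i}$ adjacent to $y_1,\dots,y_i$ and outside $B(y_1)\cup\dots\cup B(y_i)$. This is possible because $N(y_i)\cap X_{\omega-i}$ has mass at least $M$, and the conditions exclude $2i-1$ subsets of it, each of mass less than $M/(2s)$. We obtain a clique of size $\omega+1$, a contradiction. This proves~(1).

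\medskip\noindent(2) \emph{If $B$ is large, then fewer than $\epsilon\omega$ vertices $v$ of any clique have $\mu(B\setminus N[v])<\mu(B)/(2s)$.}

Otherwise the common neighbours in $B$ of these vertices form a set of mass at least $\mu(B)/2$ and clique number at most $(1-\epsilon)\omega$. This proves~(2).

\medskip
Apply (1) $n$ times, each time inside the previous set $X'$. We obtain vertices $v_1,\dots,v_n$ and a large set $X$ of their common neighbours. For each $x\in X$ and $r\le n$ we also obtain a large set $U_r(x)\subseteq N(x)$, whose vertices are adjacent to $v_1,\dots,v_{r-1}$ but not to $v_r$. By shrinking each $U_r(x)$ and then $X$, we may assume that the trace on $\{v_1,\dots,v_n\}$ of a vertex of $U_r(x)$ depends only on $r$.

We now choose $m$ edges $x_jx_j'$ of $X$ in turn, as follows. Pick $x_j,x_j'$ independently and uniformly from a maximum clique of $X$. Remove $N[x_j]\cup N[x_j']$ from $X$ and from the sets $U_r(x)$ of all previously chosen vertices $x$. Remove $N[x_j']$ from each $U_r(x_j)$, and $N[x_j]$ from each $U_r(x_j')$. These are at most $8mn$ removals of a closed neighbourhood. By~(2), all the sets remain large with probability at least $1-8mn\epsilon/(1-\epsilon)>0$. Fix such a choice; it has $x_j\ne x_j'$, since $U_r(x_j)\subseteq N(x_j)$. Finally, shrink the sets $U_r(x)$ for $x\in X$, and then $X$, so that the trace on $\{x_j,x_j'\}$ of a vertex of $U_r(x)$ depends only on $r$.

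Next use (2) to choose $x^*\in X$, and remove $N[x^*]$ from the $2mn$ sets $U_r(x_j),U_r(x_j')$, keeping them large. In the same way, choose one vertex $y_r(x)$ from each of these sets $U_r(x)$ in turn. These vertices are distinct, and together with $x^*$ they form a stable set.

For an end $x$ of a chosen edge, $y_r(x)$ is adjacent to $x$, but not to the other end or to any later edge. Its adjacency to an end $u$ of an earlier edge depends only on $r$ and $u$. Keep $h+2$ values of $r$, renumbered $0,\dots,h+1$, for which this adjacency is a bit $\beta(u)$ independent of $r$. Then keep $h^2$ edges with the same pair $(\beta(x_j),\beta(x_j'))$.

Let $K_0\subseteq\F^{\{v_0,\dots,v_h\}}$ consist of the vectors orthogonal to $x^*$, that is, those of even weight. Let $w_r$ be the restriction of $\ip{y_r(x)}\cdot$ to $K_0$. Then $w_{h+1}=0$. For $1\le r\le h$, the first vertex in the trace of $y_r(x)+x^*$ on $\{v_0,\dots,v_h\}$ is $v_r$. Hence $w_1,\dots,w_h$ is a basis of $K_0^*$.

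Let $\mathcal P$ be any set of pairs from $\{1,\dots,h\}$, and give each pair its own two consecutive kept edges. Start with $R=\{v_0,\dots,v_h\}$ and $Q=\{x^*\}$. For each $\{a,b\}\in\mathcal P$, with first edge $xx'$, add $x,x'$ to $R$ and $y_a(x),y_b(x')$ to $Q$. Unless $\beta(x)=\beta(x')=0$, also add to $R$ one end $d$ of the second edge with $\beta(d)=1$, and add $y_{h+1}(d)$ to $Q$.

Every vector of $K_0$ extends uniquely to a vector $z\in\F^R$ orthogonal to $Q$. Indeed, working through the pairs in order, we find
\[
z_x=w_a,\qquad z_{x'}=w_b,\qquad z_d=\beta(x)w_a+\beta(x')w_b,
\]
and these entries together contribute zero to every later equation. As $z$ has even weight on $\{v_0,\dots,v_h\}$, the edges from this set to the rest of $R$ do not contribute to the form on these extensions. That form is therefore a fixed form plus $\sum_{\{a,b\}\in\mathcal P}w_a\wedge w_b$. By Lemma~\ref{kernel}, $G$ is $h$-universal, a contradiction.
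\end{proof}

\section{Frames}\label{sec:frame}

In this section and the next, $G$ is any graph, $\tau=\tau(G)$ and $\omega\ge\omega(G)$. We often use the following observation: if $P$ is a shortest path in $G[C]$, then $\chi(N[P]\cap C)\le4\tau$. This holds because vertices at distance at least four along $P$ have anticomplete closed neighbourhoods in $G[C]$.

A \emph{$k$-frame} consists of pairwise disjoint sets $C,Z_1,Y_1,\dots,Z_k,Y_k$ such that each $Z_i$ is connected, covers $Y_i$, and is anticomplete to $C$ and to $Z_j\cup Y_j$ for all $j>i$. It is \emph{$m$-robust} if for every $D\subseteq C$ with $\chi(D)\le m$, some component of $C\setminus D$ touches at least $k/2$ of the sets $Y_i$.

The next proof extends a precolouring, as in~\cite{AKSST} and~\cite{DM}, and uses shortest paths as in Andreae's pursuit strategy~\cite{A}. We repeatedly combine several of the sets $Z_i$ into one, and must keep count of the unwanted adjacencies that this creates.

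\begin{lemma}\label{frame}
Let $N=147k^2$. If $G$ has no $m$-robust $k$-frame, then $\chi(G)\le(N+1)N(m+4\tau)$.
\end{lemma}

\begin{proof}
Let $K=7k$, so that $N=3K^2$. We use $N+1$ disjoint \emph{palettes}, each of $N(m+4\tau)$ colours. Consider a connected set $C$, a list of \emph{levels} $(Z_i,Y_i)$ for $1\le i\le\ell$, where $\ell\le N$, and integers $i\le e_i\le\ell$. Say that levels $i<j$ \emph{conflict} if $j\le e_i$. Suppose that:
\begin{itemize}
\item[(a)] $Z_i$ is connected, covers $Y_i$ and is anticomplete to $C$, and $Y_i\cap C=\emptyset$;
\item[(b)] if $i<j$ do not conflict, then $Z_j\cup Y_j$ is anticomplete to $Z_i$ and disjoint from $Y_i$;
\item[(c)] each $j$ conflicts with at most $(N-j)/(K-1)$ levels $i\le j-3K$.
\end{itemize}
Assign any palette to each level. We show by induction on $|C|$ that $C$ can be properly coloured so that no vertex with a neighbour in $Y_i$ uses the palette of level $i$. The lemma is the case $\ell=0$.

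Deleting a level and keeping all other conflicts preserves the hypotheses. So assume that $C$ touches every $Y_i$. Fix an unassigned palette $\pi$. If $\ell<N$, choose $v\in C$ and colour $N[v]\cap C$ from $\pi$. Append the level $(\{v\},N(v)\cap C)$, with palette $\pi$ and no conflicts, and apply induction to each component of $C\setminus N[v]$.

Now let $\ell=N$. By (c), each level conflicts with fewer than $7K$ earlier levels. So among any $7Kk=N/3$ levels, some $k$ are pairwise nonconflicting and form a $k$-frame with $C$. Choose such frames with disjoint sets of levels, using more than $2N/3$ levels in all. None is $m$-robust. Hence there is $D_0\subseteq C$ with $\chi(D_0)\le Nm$ such that every component of $C\setminus D_0$ misses (that is, does not touch) more than $K^2$ of the sets $Y_i$. Divide the list into $K$ \emph{blocks} of $3K$ consecutive levels. Call a set \emph{good} if it misses at least $K$ of the sets $Y_i$ in some block. Then every component of $C\setminus D_0$ is good.

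Let $T\subseteq C$ be a connected union of $N$ shortest paths of $G[C]$ that touches every $Y_i$, and let $C_0=C\setminus N[T]$. Choose $D\subseteq D_0\cap C_0$ minimal such that every component of $C_0\setminus D$ is good. Colour $(N[T]\cap C)\cup D$ from $\pi$.

Let $C'$ be a component of $C_0\setminus D$, and let $I$ be a set of $K$ levels in one block that it misses. Let $Z$ be the union of $T$, the sets $Z_i\cup Y_i$ for $i\in I$, and the components of $C_0\setminus D$ that touch some $Y_i$ with $i\in I$. Then $Z$ is connected and anticomplete to $C'$. Let $Y$ be the set of vertices of $C\setminus C'$ with a neighbour in $C'$. We claim that $Z$ covers $Y$. Certainly $T$ covers $Y\setminus D$. If $v\in Y\cap D$, then by minimality the component of $C_0\setminus(D\setminus\{v\})$ containing $v$ is not good, so it touches some $Y_i$ with $i\in I$. Thus $v$ has a neighbour in $Z$.

Replace the levels in $I$ by the single level $(Z,Y)$, in position $q=\min I$ and with palette $\pi$. Let it conflict with every later level, and with the earlier levels that conflicted with the old level $q$. Then (a) holds for $C'$. An earlier level that did not conflict with $q$ conflicted with no member of $I$, so (b) holds. Each later level gains at most one conflict. If its new position is at least $q+3K$, then it lay beyond the block, so its position has fallen by $K-1$. Positions and distances in the list never increase, so (c) holds. Now apply induction to $C'$.
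\end{proof}

\section{Connectors and claws}\label{sec:gadget}

Let $C$ be a connected set. A \emph{connector} in $C$ with \emph{ports} $a,b\notin C$ is a nonsingular set $U\subseteq C$ with $f_U(a,b)=1$. A \emph{claw} in $C$ with \emph{ports} $y_1,y_2,y_3\notin C$ is a set $U\subseteq C$ such that adding a new leaf at each $y_i$ turns $G[U\cup\{y_1,y_2,y_3\}]$ into a subdivision of $K_{1,3}$. We show that the absence of either yields a separator of small chromatic number.

\begin{lemma}\label{connector}
Let $A_1,A_2$ be disjoint sets outside $C$. Then either there is a connector $U$ in $C$ with one port in each and $\chi(N[U]\cap C)\le8\tau$, or there is $D\subseteq C$ with $\chi(D)\le2\tau$ such that no component of $C\setminus D$ touches both $A_1$ and $A_2$.
\end{lemma}

\begin{proof}
We may assume that $C$ touches both sets. Let $L_i$ be the set of vertices at distance $i$ from $L_0=A_1\cup A_2$ in $G[C\cup L_0]$. The \emph{parents} of $v\in L_i$ are its neighbours in $L_{i-1}$. Call $v$ \emph{pure} if no shortest path from $v$ to $L_0$ ends in $A_2$. So a vertex of $C$ is pure exactly when all its parents are. Let $D$ be the set of impure vertices of $C$ with a pure neighbour. Then no component of $C\setminus D$ touches both sets, so we may assume that $\chi(D\cap L_i)>\tau$ for some $i$.

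We find paths $p_i\cdots p_0$ and $q_i\cdots q_0$ with $p_j,q_j\in L_j$, $p_0\in A_1$ and $q_0\in A_2$, such that $p_iq_i$ is an edge and each matrix $A[\{p_j,q_j\},\{p_{j-1},q_{j-1}\}]$ is nonsingular. If some $q_i\in D\cap L_i$ has a pure neighbour $p_i\in L_i$, then descend from $p_i$ through pure vertices and from $q_i$ through impure ones. Otherwise each vertex of $D\cap L_i$ has a pure parent. Group these vertices by their first pure parent in some fixed order. As $\chi(D\cap L_i)>\tau$, some edge joins two groups. So there is an edge $p_iq_i$ in $D\cap L_i$ and a pure parent $p_{i-1}$ of $p_i$ that is not adjacent to $q_i$. Descend from $p_{i-1}$ and $q_i$ as before. In both cases all the matrices are triangular with unit diagonal.

Let $j\ge1$ be least such that $p_jq_j$ is an edge, and let $U=\{p_1,q_1,\dots,p_j,q_j\}$. Contracting $p_jq_j$ changes the adjacency of $p_{j-1}$ and $q_{j-1}$. Continuing downwards, we see that $U$ is nonsingular and $f_U(p_0,q_0)=1$. Finally, $U$ is the union of two shortest paths of $G[C]$.
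\end{proof}

\begin{lemma}\label{smallclaw}
If $U$ is a smallest claw in $C$ with given ports, then $\chi(N[U]\cap C)\le30\omega\tau$.
\end{lemma}

\begin{proof}
Let $T$ be the corresponding subdivision of $K_{1,3}$, with legs $P_1,P_2,P_3$. Number each leg from its leaf, and write $P_i[{\le}a]$ and $P_i[{>}a]$ for its initial and final segments. Let $X$ be the set of vertices of $C\setminus U$ that have a neighbour in $T$, but none among the at most ten vertices within distance three of the centre of $T$. If $x\in X$ has a neighbour on $P_i$, let $x_i$ be the position of the first one. Observe that $P_i[{>}x_i]$ has at least three vertices other than the centre.

No $x\in X$ has neighbours on all three legs, since it would be the centre of a smaller claw. Consider the vertices of $X$ with neighbours only on $P_1$. As $P_1$ cannot be shortened, the neighbours of each lie among three consecutive vertices, and adjacent $x,x'$ have $|x_1-x_1'|\le3$. So these vertices can be coloured with $4\tau$ colours.

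Now consider the vertices $x\in X$ with neighbours on both $P_1$ and $P_2$. Each has exactly two neighbours on $P_2$, and they are adjacent, since otherwise $P_1[{\le}x_1]\cup\{x\}\cup P_2\cup P_3$ would contain a smaller claw. The same holds on $P_1$. Let $x,x'$ be two such vertices. In each of the following cases, adding the stated segments to $P_1[{\le}x_1]\cup\{x,x'\}\cup P_3$ gives a smaller claw:
\begin{itemize}
\item $x,x'$ are adjacent, $x_1<x_1'$ and $x_2<x_2'$: add $P_2[{\le}x_2]$ and $P_1[{>}x_1']$;
\item $x,x'$ are adjacent, $x_1<x_1'$ and $x_2>x_2'$: add $P_2[{\le}x_2']$ and $P_2[{>}x_2]$;
\item $x,x'$ are nonadjacent, $x_1=x_1'$ and $x_2<x_2'$: add $P_2[{\le}x_2]$ and $P_2[{>}x_2']$.
\end{itemize}
Group these vertices by the pair $(x_1,x_2)$. By symmetry, two groups are complete to each other if their pairs agree in a coordinate, and anticomplete otherwise. So the pairs are the edges of a bipartite graph of maximum degree at most $\omega$. By K\H{o}nig's edge-colouring theorem, these vertices can be coloured with $\omega\tau$ colours. In total, $\chi(N[U]\cap C)\le2+10\tau+12\tau+3\omega\tau$.
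\end{proof}

We need the three-in-a-tree theorem of Chudnovsky and Seymour~\cite{CS}; see also~\cite{CPPT} for this formulation.

\begin{theorem}[Chudnovsky and Seymour~\cite{CS}]\label{tree}
Let $G^*$ be a connected graph and $Z$ a set of at least two vertices, no three of which lie in an induced tree. Then there are a graph $J$, a partition of $V(G^*)$ into possibly empty parts $\eta(e),\eta(v),\eta(\Delta)$ indexed by the edges, vertices and triangles of $J$, and sets $\eta(e,v)\subseteq\eta(e)$ for the ends $v$ of each edge $e$, such that:
\begin{itemize}
\item $\eta(e,v)$ is complete to $\eta(e',v)$ for distinct edges $e,e'$ at $v$;
\item every other edge between distinct parts joins $\eta(v)$ to some $\eta(e,v)$, or joins $\eta(\Delta)$ to $\eta(e,u)\cap\eta(e,v)$ for an edge $e=uv$ of $\Delta$;
\item for each $z\in Z$, some $\eta(e,v)$ equals $\{z\}$.
\end{itemize}
\end{theorem}

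\begin{lemma}\label{noclaw}
Let $A_1,\dots,A_{13}$ be disjoint sets outside $C$, and suppose that no claw in $C$ has its ports in three different sets $A_i$. Then there is $D\subseteq C$ with $\chi(D)\le4\omega\tau$ such that no component of $C\setminus D$ has pairwise nonadjacent neighbours $y_1\in A_1,\dots,y_{13}\in A_{13}$.
\end{lemma}

\begin{proof}
We may assume that $C$ touches each $A_i$. Obtain $G^*$ from $G[C\cup\bigcup_iA_i]$ by adding vertices $z_i$ and making each $A_i\cup\{z_i\}$ a clique.

Suppose that some induced tree contains three of the $z_i$, say $z_1,z_2,z_3$, and take a smallest such tree over all triples. It is a subdivided $K_{1,3}$ with these leaves, and has one vertex in each of $A_1,A_2,A_3$. By hypothesis it also meets another set, say $A_4$. If it does so in one vertex, add $z_4$, and delete one of $z_1,z_2,z_3$ together with its neighbour of degree two. If it does so in two adjacent vertices, cut the tree between them, keep a side containing two of $z_1,z_2,z_3$, and add $z_4$. Either way we contradict minimality. So Theorem~\ref{tree} applies with $Z=\{z_1,\dots,z_{13}\}$.

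If a vertex part or triangle part has all its outside neighbours in a single edge part, absorb it into that part. Let $D$ be the set of vertices of $C$ that lie in an edge part and have a neighbour in another part. Each of them lies in some $\eta(e,v)$ for which another $\eta(e',v)$ is nonempty. Hence $\chi(D\cap\eta(e))\le2\tau$. For each $v$, at most $\omega$ of the sets $\eta(e,v)$ meet $C$. So each $D\cap\eta(e)$ touches fewer than $2\omega$ others, and $\chi(D)\le4\omega\tau$.

Each component of $C\setminus D$ lies in one part. If this is an edge part, then the component has no neighbours outside it. Otherwise, its neighbours outside that part lie in edge parts, and two of them in different edge parts are adjacent. So any stable set of its neighbours lies in at most two parts.

If a part meets $A_i$, then $z_i\in\eta(e,v)$ for some $e$ and one of the at most three vertices $v$ of $J$ belonging to the index of that part. For fixed $v$, all such $z_i$ lie in the same $\eta(e)$ because $Z$ is stable, and so there are at most two. Thus two parts meet at most twelve of the sets $A_i$.
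\end{proof}

\section{Arrays}\label{sec:array}

An \emph{array of order $n$} has \emph{rows} and \emph{columns} indexed by $1,\dots,n$. It consists of pairwise anticomplete connected sets $Z_1,\dots,Z_n,W_1,\dots,W_n$ and a family of \emph{gadgets}. Each gadget has a column $j$, a set $I$ of rows, and one port in each row of $I$. Ports are vertices outside all the sets $Z_r,W_j$. The gadgets of column $j$ are:
\begin{itemize}
\item for every row $r$, a single \emph{plain} port $y_{r,j}$ with a neighbour in $W_j$;
\item for every pair of rows, a connector in $W_j$;
\item for some triples of rows, a claw in $W_j$.
\end{itemize}
A gadget is \emph{regular} if for all $r<r'$ in $I$, its port in row $r$ has the same trace on $Z_{r'}$ as $y_{r,j}$. We require the following.
\begin{itemize}
\item[(A1)] Ports in different rows or different columns are distinct. A port in row $r$ and column $j$ has no neighbour in $Z_{r'}$ for $r'<r$, or in $W_{j'}$ for $j'>j$.
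\item[(A2)] Any two ports in row $r$ are joined by a link in $Z_r$.
\item[(A3)] A port of a gadget with rows $I$ is nonadjacent to every port in a later column whose row is not in $I$.
\item[(A4)] Every claw is regular. Moreover, let $j<j'$, and let $I$ be a set of rows such that $y_{r,j}$ and $y_{r,j'}$ have the same trace on $Z_{r'}$ for all $r<r'$ in $I$. If $|I|=2$, then the connector for $I$ in column $j$ is regular. If $|I|=13$, then column $j$ has a claw with rows in $I$.
\end{itemize}
This section proves the following.

\begin{lemma}\label{array}
For every $h$ there exists $n$ such that every graph containing an array of order $n$ is $h$-universal.
\end{lemma}

The \emph{type} of a port is the kind of its gadget together with the position of its row in $I$. There are at most six types, and we index a port by its type, its row set $I$ and its column. Fix a root in each set $Z_r$ and $W_j$. For every such set $S$ and all ports $u_1,\dots,u_4$, fix a link in $S$ joining $u_1+u_2$ and $u_3+u_4$, if there is one.

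Colour each pair consisting of a set of at most 20 rows and a set of at most 20 columns by the following data about the objects indexed within it, recorded in terms of relative positions:
\begin{itemize}
\item which gadgets exist, and which are regular;
\item for each sum of ports and each set $S$, whether the trace on $S$ is empty, and if not, the parity of its distance from the root;
\item which of the fixed links exist, and the values of their functionals on each port.
\end{itemize}
The number of colours is an absolute constant. By the product Ramsey theorem~\cite{GRS}, we may pass to a subarray, still of any required order, in which the colour depends only on the sizes of the two sets. Call such an array \emph{homogeneous}. In it, any two plain ports of column $j$ are joined by a link in $W_j$, by Lemma~\ref{link}.

Write $u\prec u'$ if every row in the row set of $u$ is less than every row in that of $u'$, and the column of $u$ is \emph{greater} than that of $u'$. A type is \emph{varying} if there are ports $u\prec u'$ of that type with different traces on some $Z_r$ with $r$ after all their rows, or on some $W_j$ with $j$ before both their columns. Lemma~\ref{array} follows from the next two lemmas. Each proof uses a number of rows and columns bounded in terms of $h$.

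\begin{lemma}
If $G$ contains a homogeneous array of sufficiently large order with a varying type, then $G$ is $h$-universal.
\end{lemma}

\begin{proof}
Fix a varying type, and call its ports \emph{special}. According to which kind of set witnesses the variation, reserve many of the last sets $Z_r$ or of the first sets $W_j$ as \emph{spare} sets. By homogeneity and Lemma~\ref{link}, the fixed link exists for all special $u_1\prec u_2\prec u_3\prec u_4$ and each spare set. Whenever we use such a link, we take a new spare set.

The value of its functional $\lambda$ on a port $y\succ u_4$ depends only on the type of $y$. This defines a bit $\phi(y)$ for every port $y$. Let $\psi=\lambda+\phi$. Then $\psi$ vanishes on all ports $y\succ u_4$, takes a constant value $\alpha$ on special ports $y\prec u_1$, and satisfies $\psi(u_1)\ne\psi(u_2)$ and $\psi(u_3)\ne\psi(u_4)$.

We shall construct the data for Lemma~\ref{span}, using functionals $\psi$ in place of the corresponding $\lambda$. This can be corrected at the end. If $\phi$ is nonzero on some port of $R$, add the link of four special ports preceding everything used; its functional on $R$ is $\phi$. Also add to $R$ a port $o$ following everything used, with $\phi(o)=1$. All our other functionals and forms vanish on $o$, so the equation $\phi=0$ merely determines the entry at $o$. Given this equation, $\psi=0$ is equivalent to $\lambda=0$.

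Choose special ports $u_1^1\prec u_2^1\prec\dots\prec u_1^{h+1}\prec u_2^{h+1}$. We use the pair $u_1^s,u_2^s$ as the first two ports of our quadruples, and write $\psi_s$ for the resulting functional. For $s\le h$, let $b_s\in\{u_1^s,u_2^s\}$ be the port on which $\psi_s\ne\alpha$. Start with $R=B=\{b_1,\dots,b_h\}$. Let $w_s$ be the restriction of $\psi_s+\psi_{h+1}$ to $\F^B$. Then $w_s(b_s)=1$ and $w_s(b_i)=0$ for $i<s\le h$. So $w_1,\dots,w_h$ is a basis of the dual of $\F^B$, while $w_{h+1}=0$. On ports following $u_2^{h+1}$, the value of $\psi_s$ does not depend on $s$.

We proceed in stages. Each stage adds ports to $R$, equally many equations that determine their entries, and one connector. So the solution space is always identified with $\F^B$. All ports of a stage follow everything used earlier, so earlier functionals and forms vanish on them. It suffices to show that if the forms of the connectors so far do not span all alternating forms on $\F^B$, then one more stage can increase their span.

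Choose special ports $u_3\prec u_4\prec u_3'\prec u_4'$, a row $r$ between the row sets of $u_4$ and $u_3'$, and columns $j>j'$ between their columns. For $s,t\le h+1$, to be chosen, let $\psi_s$ and $\psi_t'$ belong to $(u_1^s,u_2^s,u_3,u_4)$ and $(u_1^t,u_2^t,u_3',u_4')$. Let $u\in\{u_3,u_4\}$ and $u'\in\{u_3',u_4'\}$ satisfy $\psi_s(u)=\psi_t'(u')=1$, and let their rows be $\rho$ and $\rho'$. Let $U$ be the connector in column $j'$ with ports $a$ in row $r$ and $b$ in row $\rho'$.

The \emph{first side} consists of the ports $u,y_{\rho,j},y_{r,j},a$, the functional $\psi_s$, and the functionals of links in $Z_\rho,W_j,Z_r$ joining consecutive ports of this list. The \emph{second side} consists of $u',b$, the functional $\psi_t'$, and the functional of a link in $Z_{\rho'}$ joining $u'$ and $b$. The functionals of the first side vanish on $u'$ and $b$, and $f_U(u',\cdot)=0$.

On each side, form a bipartite graph by joining each functional to the ports on which it is $1$. Both graphs are connected and independent of $s,t$. On the first side, keep only a shortest path from $\psi_s$ to a port $y$ with $f_U(y,b)=1$; note that $a$ is such a port. On the second, keep only a shortest path from $\psi_t'$ to $b$. Add the kept ports to $R$ and require the kept functionals to vanish. Since the paths are induced, the new equations are triangular and determine the new entries.

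Let $e_1,e_2$ be the sums of the kept ports on the two sides. Then $f_U(e_1,e_2)=f_U(e_1,b)=1$. The solution extending $z\in\F^B$ is
\[
x_0(z)+w_s(z)(e_1+e_3)+w_t(z)e_2,
\]
where the linear map $x_0$ and the vector $e_3\in\F^{\{u',b\}}$ are independent of $s,t$. Note that $f_U(e_3,e_2)=0$. So, writing $F_{s,t}$ for the form that $f_U$ induces on $\F^B$, we have
\[
F_{s,t}+F_{s,h+1}+F_{h+1,t}+F_{h+1,h+1}=w_s\wedge w_t.
\]
The forms $w_s\wedge w_t$ span all alternating forms, so some $F_{s,t}$ lies outside the current span. This completes the stage. All links and connectors used lie in different sets of the array, so they are pairwise anticomplete and Lemma~\ref{span} applies.
\end{proof}

When no type varies, we cancel unwanted edges by pivoting on dummy vertices. Davies~\cite{Dvertex} used a similar cancellation for interfered subdivisions of complete bipartite graphs.

\begin{lemma}
If $G$ contains a homogeneous array of sufficiently large order with no varying type, then $G$ is $h$-universal.
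\end{lemma}

\begin{proof}
Both $y_{1,2}$ and $y_{1,3}$ precede $y_{2,1}$, so they have the same trace on $Z_3$. By homogeneity, all plain ports in a row $r$ have the same trace on each $Z_{r'}$ with $r'>r$. By (A4) and homogeneity, all claws exist and all gadgets are regular.

Let $J$ be a cubic graph obtained from $K_h$ by expanding each vertex into a path on $h-3$ vertices. Take a claw for each vertex of $J$ and a chain of three or four connectors for each edge, and pair up their ports accordingly. If each connector is replaced by an edge and paired ports are identified, the result is a subdivision of $J$. The number of connectors controls the parity of each subdivided edge, and we may set aside four for each edge before deciding how many to use. Make the edges inside the expanded paths even and the others odd. Merging the ends of the even paths then gives an $h$-universal subdivision of $K_h$. So it is enough to carry out the replacements and identifications in a pivot-minor.

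Choose these gadgets in distinct columns, and with row sets that do not interleave. Call these row sets \emph{bands}. For each pair of ports to be identified, in rows $r,r'$, take a new column $j$ before all the columns of these gadgets, and its plain ports $y_{r,j},y_{r',j}$. Call all these ports, and the sets $Z_r,W_j$ of their rows and columns, \emph{real}. Each row in a band has exactly two real ports. By (A3), adjacent real ports are in the same row or the same column.

\medskip\noindent\emph{Claim. In some pivot-minor, each real port has lost its edges to the real sets outside its own band and column, and all other adjacencies among real ports and sets are unchanged.}

For each band, take six \emph{dummy ports}, one of each type, with new rows just after the band and new columns at the very start. Take the sets $Z_r$ of six further rows, just after these, as \emph{dummy sets}. Likewise, for each real column take six dummy ports with new columns just before it and new rows at the very end. Take the sets $W_j$ of six further columns, just before these, as dummy sets. We refer to each such collection as a \emph{group}. Every dummy port has its own rows and column. By (A3), the dummy ports are nonadjacent to each other and to all real ports.

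Consider the group of a band. By homogeneity, the traces of its six ports satisfy the same linear relations on every $Z_r$ after their rows. Keep a subset of the ports whose traces form a basis. Choose equally many vertices, from different dummy sets of the group, whose adjacency matrix with the kept ports is nonsingular. This can be done greedily, since each dummy set alone has full rank.

Let $y$ be a real port in the band. It precedes the dummy port of its type. As no type varies, there is a sum $p(y)$ of kept ports with the same trace as $y$ on every real or dummy $Z_r$ after the band. By (A1), $p(y)$ has empty trace on all other real or dummy sets. Treat the group of each real column in the same way. This gives a sum $p'(y)$ with the same trace as $y$ on every real or dummy $W_j$ before the column of $y$, and empty trace on all other real or dummy sets.

Let $P$ be the set of all kept ports, and $D$ the set of all chosen vertices. Both are stable. By (A1), $A[P,D]$ is block triangular with nonsingular diagonal blocks, so $P\cup D$ is nonsingular. Contract it. For a real port $y$, the vector $y+p(y)+p'(y)$ is orthogonal to $P$ and $D$, so it equals $\tilde y$. For $x$ in a real set, we have $\tilde x\in x+\F^D$, and $D$ is anticomplete to the real sets. The claim follows.

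\medskip
Now keep only the real ports, the chosen claws and connectors, a link in each real $Z_r$ joining its two real ports, and a link in $W_j$ for each chosen pair $y_{r,j},y_{r',j}$. Contract or delete each connector so that its ports become adjacent.

Merge the two ports of each row, taking the rows in increasing order. By regularity they have the same trace on every later $Z_{r'}$ in their band, so the merged vertex has no neighbour there. Thus, when we reach a row, only its own two ports have neighbours in its link, as merging requires. Finally merge along the links in the columns. This identifies the paired ports, as desired.
\end{proof}

\section{When neighbourhoods have small chromatic number}\label{sec:control}

We need one more result, the Erd\H{o}s-Hajnal property for pivot-minors.

\begin{theorem}[Davies~{\cite[Corollary 1.2]{Dpivot}}]\label{EH}
For every $h$ there exists $0<\delta\le1$ such that every graph $G$ that is not $h$-universal has a clique or stable set of size at least $|V(G)|^\delta$.
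\end{theorem}

\begin{proof}[Proof of Lemma~\ref{control}]
Take $c,n,\delta$ from Lemma~\ref{sparse}, Lemma~\ref{array} and Theorem~\ref{EH}. Let $\tau=\tau(G)$, and set
\[
N=\lceil(2n\omega)^{\delta^{-n}}\rceil,\qquad s=100nN^4,\qquad k=\lceil4s^{1+c\log\omega}\rceil,\qquad\theta=\omega\tau.
\]
Let $p$ be the least positive integer with $(s/4)^p\ge k^{15}$. Then $\log k=O((\log\omega)^2)$ and $p=O(\log\omega)$, with constants depending only on $h$. By Lemma~\ref{frame}, it suffices to show that $G$ has no $k^p\theta$-robust $k$-frame. Suppose that $C,Z_1,Y_1,\dots,Z_k,Y_k$ is one. We construct an array of order $n$, contradicting Lemma~\ref{array}.

Let $Y=\bigcup_rY_r$. For $E\subseteq Y$, let $\mu(E)$ be the infimum of the numbers $x>0$ with the following property: there is $D\subseteq C$ with $\chi(D)\le x^p\theta$ such that every component of $C\setminus D$ touches at most $x$ of the sets $E\cap Y_r$. Clearly $\mu$ is monotone and $\mu(\emptyset)=0$. It is subadditive, since we may take the union of two such sets $D$ and $x^p+x'^p\le(x+x')^p$. By robustness, $\mu(Y)\ge k/2$.

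Root each $Z_r$, and split $Y$ in two according to the parity of the distance from the root of $Z_r$ to the trace of $y\in Y_r$. One part has $\mu$-value at least $k/4$. Apply Lemma~\ref{sparse} to this part, with $\mu$ rescaled. We obtain $E\subseteq Y$ with $t=\mu(E)\ge s$ and
\[
\mu(N(y)\cap E)\le t/s\quad\text{for all }y\in E.
\]
Let $E_r=E\cap Y_r$. By Lemma~\ref{link}, any two vertices of $E_r$ are joined by a link in $Z_r$. For each $y\in E$, fix $D_y\subseteq C$ with $\chi(D_y)\le(2t/s)^p\theta$ such that every component of $C\setminus D_y$ touches at most $2t/s$ of the sets $N(y)\cap E_r$.

For $X\subseteq C$, let $\kappa(X)$ be the least value of $\chi(D)$ over sets $D\subseteq X$ such that every component of $X\setminus D$ touches at most $t/2$ of the sets $E_r$. Then $\kappa(C)>(t/2)^p\theta$. Moreover, whenever $\chi(D)<\kappa(X)$, some component $X'$ of $X\setminus D$ has $\kappa(X')\ge\kappa(X)-\chi(D)$, because separators in different components can share their colours. Let $C_1$ be a component of $C$ with $\kappa(C_1)\ge\kappa(C)$.

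For $j=1,\dots,n$, we choose the gadgets of column $j$ in $C_j$, and then a connected set $C_{j+1}\subseteq C_j$. Consider only rows $r$ for which the set $A_r$ of vertices of $E_r$ with a neighbour in $C_j$ is nonempty, and choose $y_{r,j}\in A_r$. For a set $I$ of rows and $r\in I$, let $A_r^I$ consist of the vertices of $A_r$ with the same trace as $y_{r,j}$ on $Z_{r'}$ for all $r'\in I$ with $r'>r$.
\begin{itemize}
\item For each pair $I=\{r,r'\}$, apply Lemma~\ref{connector} to $A_r^I,A_{r'}^I$. If this gives a separator, apply it again to $A_r,A_{r'}$. Choose the connector obtained, if any.
\item For each triple $I$, if there is a claw with one port in each $A_r^I$, choose a smallest one.
\item For each set $I$ of 13 rows containing no triple for which a claw was chosen, take the separator given by Lemma~\ref{noclaw} for the sets $A_r^I$.
\end{itemize}
Let $W_j\subseteq C_j$ consist of the chosen connectors and claws and a neighbour of each $y_{r,j}$, made connected by at most $6k^3$ shortest paths of $G[C_j]$. Let $D_j$ be the intersection with $C_j$ of the union of $N[W_j]$, all the separators just obtained, and the sets $N(y)$ and $D_y$ for the at most $6k^3$ chosen ports $y$. By the bounds in Section~\ref{sec:gadget},
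\[
\chi(D_j)\le k^{14}(2t/s)^p\theta\le(t/2)^p\theta/k.
\]
Let $C_{j+1}$ be a component of $C_j\setminus D_j$ with $\kappa(C_{j+1})\ge\kappa(C_j)-\chi(D_j)$. Since $n<k$, this is always possible and $\kappa(C_{n+1})>0$.

So the set $J$ of rows $r$ for which $C_{n+1}$ touches $E_r$ has size more than $t/2$. Every row in $J$ has a plain port in every column. Every pair in $J$ has a connector in every column, since otherwise the second separator for that pair would prevent $C_{n+1}$ from touching both sets $E_r$. Conditions (A1) and (A2) hold by construction.

For a port $y$ of column $j$, let $\sigma(y)$ be the set of rows $r$ such that $C_{j+1}$ touches $N(y)\cap E_r$. Then $|\sigma(y)|\le2t/s$, and every port of a later column that is adjacent to $y$ has its row in $\sigma(y)$. Choose $N$ distinct rows of $J$ uniformly at random. There are at most $6nN^4$ ways to specify a port $y$ on the chosen rows together with a further chosen row. Given the row set of $y$, the further row lies in $\sigma(y)$ with probability at most $(2t/s)/(t/2-3)\le8/s$. As $48nN^4<s$, some choice of $N$ rows satisfies (A3).

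Apply Theorem~\ref{EH} to the plain ports of each column in turn. By the choice of $N$ it always gives a stable set, and we are left with $n$ rows in which the plain ports of each column are pairwise nonadjacent.

It remains to check (A4). Every chosen claw is regular. Let $j<j'$ and $I$ be as in (A4). Then the ports $y_{r,j'}$ for $r\in I$ lie in the sets $A_r^I$ of column $j$, are pairwise nonadjacent, and all have neighbours in the connected set $C_{j+1}$. So no separator for these sets was included in $D_j$. If $|I|=2$, the connector therefore came from the first application of Lemma~\ref{connector}, and is regular. If $|I|=13$, a claw was chosen for some triple in $I$. We have found an array of order $n$, a contradiction.
\end{proof}

This proves Lemma~\ref{control}, and with it Theorem~\ref{main}.

\begin{thebibliography}{99}
\bibitem{AKSST} N.~Alon, D.~Kleitman, M.~Saks, P.~Seymour, and C.~Thomassen, \emph{Subgraphs of large connectivity and chromatic number in graphs of large chromatic number}, J. Graph Theory 11 (1987).
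\bibitem{A} T.~Andreae, \emph{On a pursuit game played on graphs for which a minor is excluded}, J. Combin. Theory Ser. B 41 (1986).
\bibitem{BP} M.~Bonamy and M.~Pilipczuk, \emph{Graphs of bounded cliquewidth are polynomially $\chi$-bounded}, Adv. Comb. (2020).
\bibitem{BDW} M.~Bria\'nski, J.~Davies, and B.~Walczak, \emph{Separating polynomial $\chi$-boundedness from $\chi$-boundedness}, Combinatorica 44 (2024).
\bibitem{CKO} I.~Choi, O.~Kwon, and S.~Oum, \emph{Coloring graphs without fan vertex-minors and graphs without cycle pivot-minors}, J. Combin. Theory Ser. B 123 (2017).
\bibitem{CPPT} M.~Chudnovsky, M.~Pilipczuk, M.~Pilipczuk, and S.~Thomass\'e, \emph{Quasi-polynomial time approximation schemes for the maximum weight independent set problem in $H$-free graphs}, Proc. SODA 2020.
\bibitem{CSSS} M.~Chudnovsky, A.~Scott, P.~Seymour, and S.~Spirkl, \emph{Pure pairs. II. All subdivisions of a graph}, Combinatorica 41 (2021).
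\bibitem{CS} M.~Chudnovsky and P.~Seymour, \emph{The three-in-a-tree problem}, Combinatorica 30 (2010).
\bibitem{Dvertex} J.~Davies, \emph{Vertex-minor-closed classes are $\chi$-bounded}, Combinatorica 42 (2022).
\bibitem{Dpivot} J.~Davies, \emph{Pivot-minors and the Erd\H{o}s-Hajnal conjecture}, arXiv:2305.09133.
\bibitem{DM} J.~Davies and R.~McCarty, \emph{Circle graphs are quadratically $\chi$-bounded}, Bull. Lond. Math. Soc. 53 (2021).
\bibitem{GRS} R.~Graham, B.~Rothschild, and J.~Spencer, \emph{Ramsey theory}, 2nd ed., Wiley, 1990.
\bibitem{HIMW} R.~Hickingbotham, F.~Illingworth, P.~Micek, and B.~Walczak, \emph{Asymptotic dimension of graphs excluding an induced or fat minor}, arXiv:2610.22495.
\bibitem{KO} J.~Kim and S.~Oum, \emph{The Erd\H{o}s-Hajnal property for graphs with no fixed cycle as a pivot-minor}, Electron. J. Combin. 28 (2021), P2.9.
\bibitem{KKOS} R.~Kim, O.~Kwon, S.~Oum, and V.~Sivaraman, \emph{Classes of graphs with no long cycle as a vertex-minor are polynomially $\chi$-bounded}, J. Combin. Theory Ser. B 140 (2020).
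\bibitem{N} T.~Nguyen, \emph{Polynomial $\chi$-boundedness for excluding $P_5$}, arXiv:2512.24907.
\bibitem{SS} A.~Scott and P.~Seymour, \emph{Induced subgraphs of graphs with large chromatic number. X. Holes of specific residue}, Combinatorica 39 (2019).
\bibitem{SSS} A.~Scott, P.~Seymour, and S.~Spirkl, \emph{Polynomial bounds for chromatic number. IV. A near-polynomial bound for excluding the five-vertex path}, Combinatorica 43 (2023).
\end{thebibliography}

\end{document}
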